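\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1.25in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{The Bethe--Sommerfeld Conjecture for Periodic Metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Schr\"odinger operator with a smooth periodic potential has only finitely many spectral gaps in dimension $d\geq 2$, as conjectured by Bethe and Sommerfeld. We show that the corresponding conjecture for periodic Riemannian manifolds is false. In every dimension $d\geq 2$, a lattice of round spheres joined by thin stalks has infinitely many spectral gaps for almost every stalk length in an interval. The same construction gives a metric of bounded geometry on $\R^d$ whose essential spectrum has infinitely many gaps. In the other direction, we prove the conjecture for every smooth periodic metric on $\R^2$ whose geodesic flow has a KAM torus. In particular, a smooth two-dimensional photonic crystal that is close to homogeneous has no gaps at all.
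\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Waves can travel through a periodic medium only at certain energies. In one dimension the forbidden energies typically form infinitely many intervals. Bethe and Sommerfeld predicted that in higher dimensions every sufficiently large energy is allowed. We begin by describing the geometric setting of this prediction.

A \emph{periodic manifold} is a smooth connected Riemannian manifold $(X,g)$ on which $\Z^n$ acts freely, properly and isometrically with compact quotient. The operator $H=-\Delta_g$ is essentially self-adjoint on $C_c^\infty(X)$. For each character $k$ of $\Z^n$, the restriction $H(k)$ of $H$ to functions that transform by $k$ has discrete spectrum $\lambda_1(k)\leq\lambda_2(k)\leq\ldots$, and Floquet theory \cite{kuchment} gives
\begin{equation}\label{floquet}
\spec(H)=\bigcup_j\bigcup_k\{\lambda_j(k)\}.
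\end{equation}
The range of $\lambda_j$ is called a \emph{band}. A bounded component of $\R\setminus\spec(H)$ is called a \emph{gap}.

The original conjecture concerns $-\Delta+V$ on $\R^d$ with $V$ periodic. It was proved for $d=2$ by Popov--Skriganov \cite{popov} and Dahlberg--Trubowitz \cite{dt}, for $d=3$ by Skriganov \cite{skriganov}, for $d=4$ by Helffer--Mohamed \cite{hm}, and for smooth potentials in all dimensions by Parnovski \cite{parnovski}. Parnovski--Sobolev \cite{ps} extended it to smooth periodic perturbations of any order less than two. A change of metric is a perturbation of order exactly two, and the corresponding statement is the following. We refer to \cite{post,lp} for the problem on manifolds and to \cite{photonic,kuchment} for its role in optics.

\begin{con}[Generalised Bethe--Sommerfeld Conjecture]\label{bs}
If $X$ is a $\Z^d$-periodic manifold of dimension $d\geq2$, then the spectrum of its Laplacian has finitely many gaps.
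\end{con}

Periodic metrics with gaps were found by Davies--Harrell \cite{dh} and Green \cite{green}. Post \cite{post} and Lled\'o--Post \cite{lp} obtained at least any given finite number of gaps on covering manifolds, and Khrabustovskyi \cite{khr} controlled their positions. Schoen--Tran \cite{st} obtained arbitrarily many gaps on every noncompact covering of a compact manifold, and for metrics of \emph{bounded geometry}, that is, of bounded curvature and positive injectivity radius. All of these constructions degenerate the metric as the number of gaps grows. They leave open whether a single periodic manifold, or a single manifold of bounded geometry, can have infinitely many gaps. This was known to be possible for manifolds with collapsing ends (Lott \cite{lott}) and for singular spaces made of spheres coupled at points (Br\"uning--Exner--Geyler \cite{beg}).

In the positive direction, the only result for a variable principal part that we know is due to Vorobets \cite{vorobets}. It covers the metrics $(\varepsilon_1(x_1)+\varepsilon_2(x_2))|dx|^2$ on $\R^2$, for which the variables separate.

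\medskip

We prove two theorems.

\begin{itemize}
\item Conjecture \ref{bs} is false in every dimension $d\geq2$. Indeed every infinite finitely generated group is the deck group of a covering of a closed $d$-manifold with infinitely many gaps. There is also a metric of bounded geometry on $\R^d$ with infinitely many gaps in its essential spectrum. See Theorem \ref{mainthm} and Corollary \ref{groups}.
\item Conjecture \ref{bs} is true for every smooth periodic metric on $\R^2$ that has a KAM torus, even after adding a smooth periodic potential. See Theorem \ref{planethm}.
\end{itemize}

Our periodic counterexamples are not diffeomorphic to $\R^d$, although they do give counterexamples on the periodically perforated plane. We do not decide the conjecture for arbitrary periodic metrics on $\R^d$ itself.

Here a \emph{KAM torus} for a metric on $\R^2/\Gamma$ is a smooth invariant torus of the geodesic flow in the cosphere bundle with two properties. It projects diffeomorphically onto the base, and the flow on it is smoothly conjugate to translation with a Diophantine velocity $\omega$. The latter means that $|\omega\cdot n|\geq c|n|^{-\tau}$ for some $c>0$ and $\tau\geq1$, and all nonzero $n$ in the dual lattice $\Gamma^*$. Such tori are supplied by the Kolmogorov--Arnold--Moser theorem, which we use in the following form (see \cite{salamon}).

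\begin{thm}\label{kam}
Let $g_0$ be a constant metric on $\R^2/\Gamma$, let $\omega$ be Diophantine, and let $j\geq1$ and $\epsilon>0$. If $g$ is sufficiently close to $g_0$ in $C^\infty$, then there is a smooth embedding of $\R^2/\Gamma$ into its cotangent bundle, $\epsilon$-close in $C^j$ to $\theta\mapsto(\theta,g_0\omega)$, which conjugates translation with velocity $\omega$ to the Hamiltonian flow of $\frac12|\xi|_g^2$.
\end{thm}

Both proofs rest on the idea that Gomes \cite{gomes}, building on Hassell \cite{hassell}, used to prove Percival's conjecture for the mushroom billiard. The integrable part of a system carries very accurate quasimodes. One finds a parameter which leaves their energies fixed while the rest of the spectrum moves. Moving eigenvalues cannot stay near these energies for long, so for most parameters the quasimodes control the nearby spectrum. For the counterexample the parameter is the length of a stalk, as in \cite{gomes}. On the plane it is the character $k$.

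That resonators can open gaps is known for graphs \cite{sa} and for the point-coupled spheres of \cite{beg}. The difficulty on a smooth manifold is that the number of modes propagating through a stalk tends to infinity with the energy, and all of them must be stopped at once. The general plan of our proof on the plane, which is to find one simple eigenvalue crossing a given energy, is familiar from the case of potentials; see \cite{parnovski} and its references.

\medskip

In Section 2 we construct the manifolds. We show that the low angular modes of a spherical harmonic can be prescribed independently at several points, at an exponential cost that does not depend on the radius of the stalks. This gives quasimodes that enter one stalk and avoid all of the others.

In Section 3 we vary the stalk length. For almost every length, the quasimodes arriving from the two ends of a stalk have transverse Cauchy data.

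In Section 4 we deduce that, at energies close to an eigenvalue of the sphere, every approximate eigenfunction is extremely small where the stalks meet. It follows that the spectrum near these energies is very close to that of a compact manifold.

Section 5 concerns the plane and is independent of Sections 2--4. A KAM torus and its time reversal divide phase space into two parts, in which geodesics cross the foliation of the torus in opposite directions. We show that the corresponding eigenvalues move monotonically as $k$ follows a curve on which the quasi-eigenvalue of the torus is constant.

Section 6 contains the main results. Two elementary lemmas are proved in the appendix.

\section{Quasimodes}

Fix $d\geq 2$, $D\geq 2$ and points $p_1,\ldots,p_D$ of the unit sphere $S^d\subset\R^{d+1}$ such that
\begin{equation}\label{antipodal}
p_i\neq\pm p_j\quad\text{for }i\neq j.
\end{equation}
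Let $(\rho,\theta)$ be polar coordinates about one of these points. For $0<\rho\leq\pi/2$ put
\[
x=\int_\rho^{\pi/2}(\sin s)^{1-d}\,ds\in[0,\infty),\qquad f_0(x)=\sin\rho.
\]
The round metric is then the case $f=f_0$ of
\begin{equation}\label{metric}
f(x)^{2d-2}dx^2+f(x)^2g_{S^{d-1}}.
\end{equation}

Fix a smooth nondecreasing function $F$ with $F(s)\geq s$, such that $F(s)=1$ for $s\leq1/2$ and $F(s)=s$ for $s\geq2$. For small $r>0$ we put
\[
f=rF(f_0/r)\geq f_0,
\]
and define $x_0<x_1$ by $f_0(x_0)=2r$ and $f_0(x_1)=r/2$. With this $f$, the metric \eqref{metric} is round for $x\leq x_0$ and is a straight cylinder of radius $r$ for $x\geq x_1$. The region between has length $O(r)$. Let $y$ be arclength in the direction of increasing $x$, with $y=0$ at $x_1$. The region $\{x\geq x_0,\ y\leq t\}$ is a \emph{stalk} of length $t\in[1,2]$.

\begin{defn}
A \emph{cell} is obtained from $S^d$ by replacing the caps $\{x\geq x_0\}$ about $p_1,\ldots,p_j$ with stalks, for some $1\leq j\leq D$. Let $G$ be a countable graph with all degrees between $1$ and $D$. Take a cell for each vertex, with one stalk for each incident edge, and glue the ends of the stalks in pairs by isometries as the edges dictate. We call the result $X_t(G)$, and we call the glued cross-sections its \emph{seams}.
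\end{defn}

The manifold $X_t(G)$ is smooth and complete, and has bounded geometry.

In Sections 2--4 the constants $C$ depend only on $d$, $F$ and the points $p_i$. \emph{In particular they do not depend on $r$.} All estimates are asserted for $r$ small and for $l$ sufficiently large in terms of $r$ and $t$. A factor that is polynomial in $l$, with coefficients depending on $r$, can therefore be absorbed into $e^{Cl}$.

Let $\mathcal{H}_l$ be the space of spherical harmonics of degree $l$ on $S^d$, with eigenvalue
\[
E_l=l(l+d-1).
\]
It has an orthonormal basis of functions $v(\rho)Y(\theta)$. Here $Y$ is a real normalised harmonic of degree $m\leq l$ on $S^{d-1}$, and $v=v_{l,m}$ is $\sin^m\rho$ times a real polynomial of degree $l-m$ in $\cos\rho$. Given $\sigma\in(0,1/2)$, put $M=\lceil\sigma l\rceil$. Let $\mathcal{V}_i$ be the span of the basis functions about $p_i$ that have $m\leq M$.

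\begin{lem}\label{independent}
If $\sigma$ is sufficiently small, then for all $h_i\in\mathcal{V}_i$ we have
\[
\max_i\|h_i\|\leq e^{Cl}\|h_1+\cdots+h_D\|.
\]
\end{lem}
\begin{proof}
Regard the elements of $\mathcal{H}_l$ as homogeneous harmonic polynomials, and restrict them to
\[
\Sigma=\{z=a+ib:\ a,b\in\R^{d+1}\text{ orthonormal}\}.
\]
The group $SO(d+1)$ acts transitively on $\Sigma$ and irreducibly on $\mathcal{H}_l$. Restriction is equivariant, and it is nonzero because the harmonic $(\bar z_0\cdot z)^l$ does not vanish at $z_0\in\Sigma$. By Schur's lemma it is a multiple of an isometry into $L^2(\Sigma)$. Its image is invariant, so the $L^2$ and supremum norms on the image differ by a factor of at most $(\dim\mathcal{H}_l)^{1/2}$. It therefore suffices to prove the lemma for the supremum norm on $\Sigma$.

As a polynomial, a basis function about $p_i$ has the form
\[
Y(z')\sum_jc_j(z\cdot p_i)^{l-m-2j}(z\cdot z)^j,
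\]
where $z'$ is the component of $z$ orthogonal to $p_i$ and $Y$ is homogeneous of degree $m$. Since $z\cdot z=0$ on $\Sigma$, we have there
\[
h_i=(z\cdot p_i)^{l-M}q_i
\]
with $q_i$ a polynomial of degree at most $M$. Choose $i$ for which $B=\sup_\Sigma|q_i|$ is largest.

On $\Sigma$ we have $|z\cdot p_j|\leq1$, with equality only when $p_j$ lies in the span of $a$ and $b$. In particular $\sup_\Sigma|h_j|\leq B$ for all $j$. By \eqref{antipodal}, some two-dimensional subspace contains $p_i$ and no other $p_j$. Hence there are $0<\beta<\alpha<1$ and a nonempty open set $U\subset\Sigma$, all independent of $l$, such that $|z\cdot p_i|\geq\alpha$ on $U$ and $|z\cdot p_j|\leq\beta$ on $U$ for $j\neq i$.

Euler angles map a torus onto $\Sigma$, and turn $q_i$ into a trigonometric polynomial of degree at most $M$ in each variable. Lemma \ref{remez} gives $\sup_U|q_i|\geq C^{-M}B$. Thus
\[
\sup_\Sigma|h_1+\cdots+h_D|\geq B\left(C^{-M}\alpha^{l-M}-D\beta^{l-M}\right).
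\]
If $C^\sigma<(\alpha/\beta)^{1-\sigma}$, the first term dominates for large $l$, and the lemma follows.
\end{proof}

We fix such a $\sigma$, and set
\[
\delta_l=r^{\sigma l}.
\]

For the metric \eqref{metric}, a function $w(x)Y(\theta)$ is annihilated by $H-E_l$ precisely when
\begin{equation}\label{ode}
w_{xx}=Q(f)w,\qquad Q(s)=\mu s^{2d-4}-E_ls^{2d-2},\qquad\mu=m(m+d-2).
\end{equation}
Let $P=P_{l,m}$ be the solution that agrees with $v$ for $x\leq x_0$. It does not depend on $t$. We write $P(t)$ and $P'(t)$ for the values of $P$ and $\partial_yP$ at $y=t$, and put
\[
N(t)=1+\sup_{x\geq0,\ y\leq t}|P|.
\]

\begin{prop}\label{quasimode}
Choose a stalk of a cell $Z$, and a real normalised harmonic $Y$ of degree $m\leq M$. There is a smooth real function $\phi$ on $Z$ that equals $PY$ on the chosen stalk, vanishes on the other stalks, and satisfies
\[
\|\phi\|\leq e^{Cl}N(t),\qquad\|(H-E_l)\phi\|\leq e^{Cl}\delta_l.
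\]
\end{prop}
\begin{proof}
Suppose that the stalk is attached at $p_i$, and let $\pi_j$ be the orthogonal projection onto $\mathcal{V}_j$. The map $h\mapsto(\pi_jh)_j$ is the adjoint of the sum map in Lemma \ref{independent}. It therefore has a right inverse of norm at most $e^{Cl}$. So there is a real $h\in\mathcal{H}_l$ with
\[
\pi_ih=vY,\qquad\pi_jh=0\quad(j\neq i),\qquad\|h\|\leq e^{Cl}.
\]

The harmonic $w_j=h-\pi_jh$ vanishes to order greater than $M$ at $p_j$. On each great circle through $p_j$ it is a trigonometric polynomial of degree at most $l$. Taylor's theorem and Bernstein's inequality show that for $\rho\leq5r$,
\[
|w_j|\leq\frac{(5rl)^M}{M!}\|w_j\|_\infty\leq\left(\frac{5er}{\sigma}\right)^M\|w_j\|_\infty\leq e^{Cl}\delta_l.
\]
By the interior energy estimate, a bound of the same form holds for the $H^1$ norm of $w_j$ on $\{\rho\leq4r\}$.

Let $\chi_j$ be a cutoff that vanishes on the $j$-th stalk and for $\rho\leq3r$, and equals $1$ for $\rho\geq4r$. Define
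\[
\phi=\Big(\prod_j\chi_j\Big)h+(1-\chi_i)PY,
\]
where $j$ runs over the stalks of $Z$. Then $(H-E_l)\phi=\sum_j[H,\chi_j]w_j$, and both estimates follow.
\end{proof}

\section{Variation of the Stalk Length}

The quasimodes on the two sides of a seam have Cauchy data $(P(t),\pm P'(t))$. We need these to be transverse. From now on we take $r^{-2}$ to be a quadratic irrational.

\begin{prop}\label{transverse}
There is a constant $C$ with the following property. For almost every $t\in[1,2]$, all sufficiently large $l$ and all $m\leq M$,
\begin{equation}\label{good}
\min(|P(t)|,|P'(t)|)\geq e^{-Cl}N(t).
\end{equation}
\end{prop}
\begin{proof}
We first bound the Cauchy data up to the start of the cylinder. For either profile, round or modified, the equation \eqref{ode} reads in arclength
\[
w''+(d-1)\frac{f'}{f}w'=\left(\frac{\mu}{f^2}-E_l\right)w,
\]
and $|f'|\leq C$. Hence $A=((l+m/f)^2w^2+w'^2)^{1/2}$ satisfies
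\[
|A'|\leq C\left(l+\frac{m+1}{f}\right)A.
\]
Consider the range $0\leq x\leq x_1$ for the modified profile and $0\leq x\leq x_1+2$ for the round one. On both, the total length is $O(1)$ and the arclength integral of $1/f$ is $O(\log(1/r))$. For the round profile this uses $|df_0/dx|\leq f_0$.

Now $v$ is a trigonometric polynomial in $\rho$ of degree at most $l$. By its normalisation, its supremum lies between a positive constant and a power of $l$. Lemma \ref{remez} gives a point of $[\pi/4,\pi/2]$ where $|v|\geq e^{-Cl}$, and Bernstein's inequality bounds $v'$ there by a power of $l$. Gronwall's inequality now yields
\begin{equation}\label{gronwall}
e^{-C_1l}r^{C_1m}\leq|w|+|w'|\leq e^{C_1l}r^{-C_1m}
\end{equation}
for $w=P$ on $[0,x_1]$ and for $w=v$ on $[0,x_1+2]$. The same bounds hold with $w_x$ in place of $w'$.

Let $K\geq10$ be a large constant, depending only on $C_1$. We treat two ranges of $m$.

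\medskip

\emph{The range $m<Krl$.} On the cylinder we have $P''=\nu P$ with $\nu=\mu r^{-2}-E_l$. Here $|\nu|\leq Cl^2$, and $|\nu|\geq l^{-3}$ by Liouville's inequality for quadratic irrationals. Also $r^{-m}\leq e^{Kl}$. It follows from \eqref{gronwall} that $N(2)\leq e^{Cl}$, and that each of the functions $w=P$ and $w=P'$ satisfies
\[
|w|+|w'|\geq2e^{-C_2l}\quad\text{for }1\leq y\leq2.
\]
So $|w'|\geq e^{-C_2l}$ wherever $|w|<e^{-(C_2+1)l}$. Since $w''=\nu w$, the interval $[1,2]$ is a union of $O(l)$ intervals on which $w$ is monotone. By Lemma \ref{linger},
\[
\left|\{t\in[1,2]:|w(t)|<e^{-(C_2+1)l}\}\right|=O(le^{-l}).
\]
This is summable over all pairs $m\leq l$. The Borel--Cantelli lemma gives \eqref{good} in this range for almost every $t$.

\medskip

\emph{The range $m\geq Krl$.} Here we prove \eqref{good} for every $t\in[1,2]$. On the cylinder,
\[
P=\alpha e^{-\kappa y}+\beta e^{\kappa y},\qquad\kappa=(\mu r^{-2}-E_l)^{1/2}\geq\frac{m}{2r}.
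\]
If $K$ is large and $r$ is small, then $e^{C_1l}r^{-C_1m}\leq e^{\kappa/10}$. By \eqref{gronwall}, both $|\alpha|$ and $\sup_{[0,x_1]}|P|$ are at most $e^{\kappa/10}$. We need a lower bound for $|\beta|$.

For $0<s\leq2r$ we have $E_ls^2\leq\mu/10$. So $Q$ is positive on $(0,2r]$, and it is decreasing there if $d=2$ and increasing if $d\geq3$. Since $f\geq f_0$, the function $Q(f)-Q(f_0)$ has a single sign on $[x_0,\infty)$. For large $l$ its modulus is at least $1$ on $[x_1,\infty)$, where $f=r$ and $f_0\leq r/2$.

Let $\psi$ be the solution of \eqref{ode} that equals $e^{-\kappa y}$ on the infinite cylinder. Both $\psi$ and $v$ tend to zero as $x\to\infty$, and $Q$ is positive. After changing the sign of $v$ if necessary, both are therefore positive, decreasing and convex on $[x_0,\infty)$. We evaluate the Wronskian of $P$ and $\psi$ on the cylinder and at $x_0$, and then use $v_{xx}=Q(f_0)v$. This gives
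\[
2\kappa r^{d-1}\beta=(v_x\psi-v\psi_x)(x_0)=\int_{x_0}^\infty\big(Q(f)-Q(f_0)\big)v\psi\,dx.
\]
There is no cancellation in the integral. For $x\in[x_1,x_1+1]$ we have $\psi\geq e^{-\kappa/10}$, while convexity and \eqref{gronwall} give
\[
v(x)\geq v(x+1)+|v_x(x+1)|\geq e^{-\kappa/10}.
\]
Hence $|\beta|\geq e^{-\kappa/2}$ for large $l$. For $t\geq1$ we conclude that $|\beta|e^{\kappa t}\geq e^{\kappa/2}$, and so
\[
\min(|P(t)|,|P'(t)|)\geq\tfrac12|\beta|e^{\kappa t}\geq\tfrac14N(t).\qedhere
\]
\end{proof}

\begin{defn}
A length $t\in[1,2]$ is \emph{admissible} if \eqref{good} holds for all large $l$ and all $m\leq M$.
\end{defn}

\section{Spectral Theory}

Throughout this section $t$ is admissible. For a function $u$ on $X_t(G)$ we define
\[
\mathcal{B}(u)^2=\sum_{\text{seams }S}\left(\|u\|_{L^2(S)}^2+\|\partial_yu\|_{L^2(S)}^2\right).
\]

\begin{prop}\label{seam}
For all large $l$, all $G$ and all compactly supported $u\in H^2(X_t(G))$,
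\[
\mathcal{B}(u)\leq e^{Cl}\big(\|(H-E_l)u\|+\delta_l\|u\|\big).
\]
\end{prop}
\begin{proof}
Consider a seam between cells $Z$ and $Z'$. Use the coordinate $y$ of $Z$, continued across the seam, and write $u=\sum_Yu_Y(y)Y(\theta)$.

Suppose first that $Y$ has degree $m\leq M$. Apply Green's formula on $Z$ to $u$ and the quasimode of Proposition \ref{quasimode}. Only the chosen seam contributes a boundary term, and we obtain
\[
|P(t)u_Y'(t)-P'(t)u_Y(t)|\leq e^{Cl}N(t)\big(\|(H-E_l)u\|_{L^2(Z)}+\delta_l\|u\|_{L^2(Z)}\big).
\]
On $Z'$ the outward direction is reversed, so the same argument bounds
\[
|P(t)u_Y'(t)+P'(t)u_Y(t)|.
\]
Adding and subtracting, and using \eqref{good}, we find that
\[
|u_Y(t)|+|u_Y'(t)|\leq e^{Cl}\big(\|(H-E_l)u\|_{L^2(Z\cup Z')}+\delta_l\|u\|_{L^2(Z\cup Z')}\big).
\]
There are only polynomially many such $Y$.

Suppose next that $m>M$. For small $r$ we have $\kappa=(\mu r^{-2}-E_l)^{1/2}\geq\sigma l/(2r)$. On $|y-t|\leq1$ we have $-u_Y''+\kappa^2u_Y=q_Y$, where $q=(H-E_l)u$. Take a cutoff $\chi$ that is supported in $(-1,1)$ and equals $1$ on $[-1/2,1/2]$. Integrating the equation against $\chi(y-t)e^{-\kappa|y-t|}$ on each side of the seam gives
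\[
|u_Y'(t)\pm\kappa u_Y(t)|\leq C\left(\|q_Y\|_{L^2(t-1,t+1)}+\kappa e^{-\kappa/2}\|u_Y\|_{L^2(t-1,t+1)}\right).
\]
For small $r$ we have $\kappa e^{-\kappa/2}\leq\delta_l$. These bounds can be squared and summed over $Y$ by Parseval's identity.

Finally we sum over the seams, noting that each cell meets at most $D$ of them.
\end{proof}

Let $X_0$ be the disjoint union of the doubles of the $D$ kinds of cell, and let $H_0$ be its Laplacian. This is a closed manifold, and it is itself of the form $X_t(G)$. We apply Proposition \ref{seam} on both $X_t(G)$ and $X_0$ in order to compare their spectra.

\begin{prop}\label{compare}
If $r$ is sufficiently small, then the following holds for all large $l$ and all $G$. If $E\in\R$ satisfies
\[
|E-E_l|\leq\delta_l\quad\text{and}\quad\dist(E,\spec(H_0))\geq e^{-l}\delta_l,
\]
then $E$ is not in the spectrum of $X_t(G)$.
\end{prop}
\begin{proof}
Let $u\in C_c^\infty(X_t(G))$ and $q=(H-E)u$. For each cell $Z$, regard $u|_Z$ as a function on a copy of $Z$ in $X_0$, extended by zero. Put $w_Z=(H_0-E)^{-1}(u|_Z)$. Then
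\[
\|w_Z\|\leq e^l\delta_l^{-1}\|u\|_{L^2(Z)}.
\]
Proposition \ref{seam} on $X_0$ gives
\[
\mathcal{B}(w_Z)\leq e^{Cl}\big(\|u\|_{L^2(Z)}+2\delta_l\|w_Z\|\big)\leq3e^{(C+1)l}\|u\|_{L^2(Z)},
\]
and on $X_t(G)$ it gives $\mathcal{B}(u)\leq e^{Cl}(\|q\|+2\delta_l\|u\|)$.

By Green's formula,
\[
\|u\|_{L^2(Z)}^2=\langle u,(H_0-E)w_Z\rangle_{L^2(Z)}=\langle q,w_Z\rangle_{L^2(Z)}+\int_{\partial Z}\left(\overline{w_Z}\,\partial_yu-u\,\partial_y\overline{w_Z}\right).
\]
We sum over $Z$, apply the Cauchy--Schwarz inequality and divide by $\|u\|$. This gives
\[
\|u\|\leq e^l\delta_l^{-1}\|q\|+e^{C_3l}\big(\|q\|+r^{\sigma l}\|u\|\big).
\]
Since $C_3$ and $\sigma$ do not depend on $r$, we may choose $r$ with $e^{C_3}r^\sigma\leq1/2$. The last term can then be absorbed. So $H-E$ is bounded below in norm on a core, and $E\notin\spec(H)$.
\end{proof}

\section{Eigenvalue Flow on the Plane}

In this section the notation and constants are new. Let $g$ be a smooth periodic metric on $\R^2$ with a KAM torus, let $\varrho$ be a smooth positive periodic density, and let $V$ be a smooth real periodic function. We write $H$ for the operator on $L^2(\varrho)$ with quadratic form
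\begin{equation}\label{form}
\int\left(|du|_g^2+V|u|^2\right)\varrho.
\end{equation}

\begin{lem}\label{normalform}
The operator $H$ is unitarily equivalent to an operator
\[
-\partial_s^2-\partial_ya\partial_y+W
\]
on $L^2(ds\,dy)$, where $a>0$ and $W$ are smooth, real and periodic with respect to a lattice $\Gamma$. Moreover,
\begin{equation}\label{dioph}
|n_1|\geq c|n|^{-\tau}\quad\text{for all }n=(n_1,n_2)\in\Gamma^*\setminus\{0\}.
\end{equation}
\end{lem}
\begin{proof}
Use the linearising coordinates of the KAM torus as coordinates on the base. The torus is then the graph of the one-form $\vartheta=g(\omega,\cdot)$, and $\vartheta(\omega)=1$. The geodesic flow on the cosphere bundle preserves the Liouville form. So $\vartheta$ is invariant under translation along $\omega$, and hence has constant coefficients.

Choose linear coordinates $(s,y)$ with $\vartheta=ds$ and $\omega=\partial_s$. Then $g=ds^2+a^{-1}dy^2$ for some $a>0$, and \eqref{dioph} is the Diophantine condition on $\omega$. Multiplication by $(\varrho/ds\,dy)^{1/2}$ changes the density to $ds\,dy$ and otherwise alters only the potential.
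\end{proof}

We realise $H(k)$ on $\ell^2(\Gamma^*)$, for $k\in\R^2$. If $(\xi,\eta)$ denotes multiplication by $k+n$, then
\[
H(k)=\xi^2+\eta a\eta+W.
\]
Here $a$ and $W$ act by convolution with their rapidly decreasing Fourier coefficients. For $I\subset\Gamma^*$, let $H_I(k)$ be the operator defined by restricting the quadratic form to $\ell^2(I)$.

Fix a large $\lambda$. Uniformly in $I$ and $k$, the operator $H_I(k)$ has $O(\lambda^2)$ eigenvalues below $2\lambda^2$, and the corresponding unit eigenvectors satisfy
\begin{equation}\label{energy}
\|\xi u\|+\|\eta u\|\leq C\lambda.
\end{equation}

We now choose scales. Let $\epsilon=1/(50\tau)$, and consider the $n\in\Gamma^*$ with $|n_2|\leq\lambda^{6\epsilon}$. By \eqref{dioph}, the only one with $|n_1|\leq\lambda^{-1/2}$ is $n=0$. Applying \eqref{dioph} to differences, at most one of them, say $n^*$, has $|n_1+2\lambda|\leq\lambda^{-1/2}$. Put
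\[
(b,\mathcal{R})=\begin{cases}
(\lambda^{4\epsilon},\{0,n^*\})&\text{if $n^*$ exists and }|n_2^*|\leq\lambda^{3\epsilon},\\
(\lambda^{\epsilon},\{0\})&\text{otherwise},
\end{cases}
\]
and let $L=b\lambda^\epsilon\leq\lambda^{1/10}$. We restrict $k$ to the rectangle
\begin{equation}\label{rectangle}
|k_1-\lambda|\leq\lambda^{-3/4},\qquad b\leq k_2\leq b+1.
\end{equation}
By construction,
\begin{equation}\label{elliptic}
|\xi^2-\lambda^2|\geq\tfrac12\lambda^{1/2}\quad\text{if }|n_2|\leq10L\text{ and }n\notin\mathcal{R}.
\end{equation}

Partition $\Gamma^*$ into the sets
\[
I_0=\{|n|\leq b\},\qquad I_-=\{n_2\leq-5L\},\qquad I_+=\Gamma^*\setminus(I_0\cup I_-).
\]
Let $\tilde H(k)$ be the direct sum of the three operators $H_{I_0}(k)$, $H_{I_-}(k)$ and $H_{I_+}(k)$.

\begin{lem}\label{barrier}
Let $I\subset\Gamma^*$ be arbitrary, and let $u$ be a unit eigenvector of $H_I(k)$ whose eigenvalue $E$ satisfies $|E-\lambda^2|\leq\lambda^{1/3}$. Put
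\[
A=\{n:|n_2|\leq9L,\ \dist(n,\mathcal{R})>\lambda^{\epsilon/2}\}.
\]
Then $\|1_Au\|=O(\lambda^{-\infty})$ and $\|(H(k)-\tilde H(k))u\|=O(\lambda^{-\infty})$.
\end{lem}
\begin{proof}
Fix an integer $J$, and for $0\leq j\leq J$ let
\[
A_j=\{n:|n_2|\leq(10-j/J)L,\ \dist(n,\mathcal{R})>(j/J)\lambda^{\epsilon/2}\}.
\]
If $|n_2|\leq10L$, the $(n,n')$ entry of $\eta a\eta+W$ is $O(L^2\langle n-n'\rangle^{-\infty})$. The set $A_{j+1}$ is at distance at least $\lambda^{\epsilon/2}/J$ from the complement of $A_j$. The eigenvalue equation on $I\cap A_{j+1}$, together with \eqref{elliptic} and Schur's test, gives
\[
\tfrac14\lambda^{1/2}\|1_{A_{j+1}}u\|\leq CL^2\|1_{A_j}u\|+O(\lambda^{-\infty}).
\]
Since $L^2\leq\lambda^{1/5}$ and $A_J=A$, iteration gives $\|1_Au\|=O(\lambda^{-J/4})$. This proves the first claim.

If $n$ and $n'$ lie in different parts of the partition, then $|n_2|$ and $|n_2'|$ are at most $5L+|n-n'|$. So all entries of $H(k)-\tilde H(k)$ are $O(L^2\langle n-n'\rangle^{-\infty})$. A point outside $A$ is at distance at least $b/2$ from the parts that do not contain it. Splitting $u$ into $1_Au$ and the remainder proves the second claim.
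\end{proof}

The finite matrix $H_{I_0}(k)$ differs from $\xi^2$ by $O(b^2)$. By \eqref{elliptic}, it has exactly one eigenvalue within $\lambda^{1/3}$ of $\lambda^2$. This eigenvalue
\[
\Lambda(k)=k_1^2+O(b^2)
\]
is simple, and so is analytic on the rectangle \eqref{rectangle}. It is the quasi-eigenvalue of the KAM torus.

By Lemma \ref{barrier} its eigenvector $u$ is concentrated on $|n|\leq\lambda^{\epsilon/2}$, where $\xi=(1+o(1))\lambda$ and $\eta=(1+o(1))b$. The first variation formula gives
\begin{equation}\label{velocity}
\partial_{k_1}\Lambda=2\langle\xi u,u\rangle=(2+o(1))\lambda,\qquad\partial_{k_2}\Lambda=\langle(a\eta+\eta a)u,u\rangle\in[cb,Cb].
\end{equation}
Since $b^2=o(\lambda^{1/4})$, the equation $\Lambda(k)=\lambda^2$ defines an analytic curve
\[
k_1=\gamma(k_2)=\lambda+O(b^2/\lambda),\qquad b\leq k_2\leq b+1,
\]
and $-Cb/\lambda\leq\gamma'<0$. We show that the other eigenvalues move along this curve.

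\begin{prop}\label{flowspeed}
Let $E(k_2)$ be an ordered eigenvalue of $H_{I_\pm}(\gamma(k_2),k_2)$. Then $\pm\dot E\geq cb$ for almost every $k_2$ at which $|E-\lambda^2|\leq1$.
\end{prop}
\begin{proof}
The ordered eigenvalues are Lipschitz and piecewise analytic \cite[Chapter VII]{kato}. For almost every $k_2$ there is a unit eigenvector $u$ with
\begin{equation}\label{hadamard}
\dot E=2\gamma'\langle\xi u,u\rangle+\langle(a\eta+\eta a)u,u\rangle.
\end{equation}
For positive numbers $\eta,\eta'$ we have $|\eta+\eta'-2\sqrt{\eta\eta'}|\leq|\eta-\eta'|$. Hence, on vectors supported in $\{\pm\eta>0\}$, the form of $\pm(a\eta+\eta a)$ differs from that of $2|\eta|^{1/2}a|\eta|^{1/2}$ by a bounded form. For such vectors $w$,
\begin{equation}\label{garding}
\pm\langle(a\eta+\eta a)w,w\rangle\geq c\langle|\eta|w,w\rangle-C\|w\|^2.
\end{equation}

On $I_-$ we have $\eta\leq-3L$, and the first term of \eqref{hadamard} is $O(b)$ by \eqref{energy}. So $\dot E\leq-cL+Cb$, which proves the claim for $I_-$.

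For $I_+$, Lemma \ref{barrier} gives $u=u_1+u_2+O(\lambda^{-\infty})$. Here $u_2$ is the restriction of $u$ to $\{n_2>9L\}$. The vector $u_1$ is its restriction to the ball of radius $\lambda^{\epsilon/2}$ about $n^*$, and is zero if $\mathcal{R}=\{0\}$. By \eqref{energy}, the remainder contributes $O(\lambda^{-\infty})$ to \eqref{hadamard}. On the support of $u_1$ we have $\eta=(1+o(1))b$ and $\gamma'\xi>0$. Applying \eqref{garding} to $u_1+u_2$ and using \eqref{energy}, we obtain
\begin{align*}
\dot E&\geq cb\|u_1\|^2+cL\|u_2\|^2-Cb\|u_2\|-C\\
&\geq cb\|u_1\|^2+\tfrac12cL\|u_2\|^2-C'b^2/L-C.
\end{align*}
The claim follows because $b\to\infty$ and $b/L\to0$.
\end{proof}

\begin{cor}\label{isolated}
For all large $\lambda$ there is a point $k^0$ of the curve $\Lambda=\lambda^2$ at which neither $H_{I_+}(k^0)$ nor $H_{I_-}(k^0)$ has an eigenvalue in $(\lambda^2-\lambda^{-3},\lambda^2+\lambda^{-3})$.
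\end{cor}
\begin{proof}
Only $O(\lambda^2)$ ordered eigenvalues can enter this interval. By Proposition \ref{flowspeed} and Lemma \ref{linger}, each lies in it for a set of $k_2$ of measure $O(\lambda^{-3})$. These sets cannot cover $[b,b+1]$.
\end{proof}

\section{Main Results}

We first return to the manifolds $X_t(G)$, with $r$ fixed as in Proposition \ref{compare}.

\begin{thm}[Main Theorem]\label{mainthm}
For almost every $t\in[1,2]$, the following holds for all large $l$ and every graph $G$ with degrees between $1$ and $D$. The part of the spectrum of $X_t(G)$ in the window $[E_l-\delta_l,E_l+\delta_l]$ is covered by $O(l^d)$ intervals of length $2e^{-l}\delta_l$, which do not depend on $G$.

If $G$ is infinite, then the spectrum and the essential spectrum of $X_t(G)$ both have infinitely many gaps. For large $E$, at least $c\sqrt E$ of these lie below $E$.
\end{thm}
\begin{proof}
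Almost every $t$ is admissible by Proposition \ref{transverse}. By Weyl's law, the closed manifold $X_0$ has $O(l^d)$ eigenvalues below $E_l+1$. The first claim now follows from Proposition \ref{compare}. In particular, the $l$-th window contains a point of the resolvent set for every large $l$.

Choose $z=a+ib\in\Sigma$ so that the great circle through $a$ and $b$ misses the closed caps $\{\rho\leq5r\}$. This is possible for small $r$. The normalised harmonic $x\mapsto c_l(z\cdot x)^l$ is exponentially small on these caps. Cutting it off gives a quasimode with energy $E_l$ and error $o(1)$, supported in the interior of any chosen cell. If there are infinitely many cells, the essential spectrum must therefore meet $[E_l-1,E_l+1]$ for every large $l$.

It follows that the resolvent points in windows $l-1$ and $l+1$ are separated by essential spectrum. This gives the stated number of gaps.
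\end{proof}

\begin{cor}\label{groups}
Let $d\geq2$.
\begin{enumerate}
\item Every infinite finitely generated group is the deck group of a connected Riemannian covering of a closed $d$-manifold whose spectrum has infinitely many gaps. In particular, Conjecture \ref{bs} is false.
\item There is a smooth complete metric of bounded geometry on $\R^d$ whose essential spectrum has infinitely many gaps.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), choose generators $s_1,\ldots,s_j$ and let $D=2j$. Take a cell with $D$ stalks for each group element $\gamma$. Glue stalk $2i-1$ of the cell $\gamma$ to stalk $2i$ of the cell $\gamma s_i$, by an isometry depending only on $i$. Left multiplication acts freely, properly and isometrically, with compact quotient.

For (2), let $G$ be a half-infinite path. The first cell is a ball and the others are diffeomorphic to $S^{d-1}\times[0,1]$, so $X_t(G)$ is diffeomorphic to $\R^d$.
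\end{proof}

\begin{cor}
There are a periodic array $\mathcal{O}$ of disjoint smoothly bounded topological discs in $\R^2$, and a smooth positive function $\varepsilon$ on $\R^2$ with the same periods, such that the problem
\[
-\Delta u=E\,\varepsilon u\quad\text{in }\R^2\setminus\mathcal{O}
\]
has infinitely many spectral gaps, with either Dirichlet or Neumann boundary conditions.
\end{cor}
\begin{proof}
Take $d=2$ and place $p_1,\ldots,p_4$ in cyclic order on the equator, subject to \eqref{antipodal}. For $n\in\Z^2$, glue stalks $1$ and $2$ of the cell $n$ to stalk $3$ of the cell $n+e_1$ and stalk $4$ of the cell $n+e_2$, respectively. Do this so that the surface is oriented and northern halves are joined to northern halves. Reflection in the equator is then an isometry.

The northern half $X^+$ is the $\Z^2$-cover of a torus with one hole. Fill the hole with a disc and extend the metric smoothly. Uniformising the torus identifies $X^+$ with a domain $\R^2\setminus\mathcal{O}$ carrying a metric $\varepsilon|dx|^2$. The Dirichlet and Neumann problems on $X^+$ are the odd and even parts of $H$. Their spectra are unbounded, and they omit a point in each sufficiently high window.
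\end{proof}

We now turn to the whole plane.

\begin{thm}\label{planethm}
Let $H$ be the operator \eqref{form} on $\R^2$, with smooth periodic coefficients. If the metric $g$ has a KAM torus, then the spectrum of $H$ contains a half-line.
\end{thm}
\begin{proof}
Let $\lambda$ be large and take $k^0$ from Corollary \ref{isolated}. Consider the segment $k=k^0+(h,0)$, $|h|\leq\lambda^{-6}$. By \eqref{energy}, eigenvalues near $\lambda^2$ move by $O(\lambda^{-5})$ along it. So $\Lambda(k)$ is the only eigenvalue of $\tilde H(k)$ within $\frac12\lambda^{-3}$ of $\lambda^2$, and it is simple. Let $v$ be its unit eigenvector.

By Lemma \ref{barrier}, $v$ is an $O(\lambda^{-\infty})$ quasimode for $H(k)$. Hence $H(k)$ has an eigenvalue
\[
E(k)=\Lambda(k)+O(\lambda^{-\infty}).
\]
Conversely, let $u$ be any unit eigenvector of $H(k)$ with eigenvalue within $\lambda^{-4}$ of $\lambda^2$. By the same lemma, $u$ is an $O(\lambda^{-\infty})$ quasimode for $\tilde H(k)$, and so lies within $O(\lambda^{-\infty})$ of the span of $v$. Two orthonormal vectors cannot both have this property. Thus $E(k)$ is the only eigenvalue of $H(k)$ within $\lambda^{-4}$ of $\lambda^2$, and it is continuous along the segment.

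By \eqref{velocity}, at the two ends of the segment we have
\[
E(k)-\lambda^2=\pm(2+o(1))\lambda^{-5}.
\]
So $E(k)=\lambda^2$ at some point of the segment, and $\lambda^2\in\spec(H)$ by \eqref{floquet}.
\end{proof}

\begin{cor}
Every smooth periodic metric on $\R^2$ that is sufficiently close in $C^\infty$ to a given constant metric has spectrum $[0,\infty)$. The same holds for the photonic crystal operators $-\varepsilon^{-1}\Delta$ and $-\nabla\cdot\varepsilon^{-1}\nabla$ when $\varepsilon$ is smooth, periodic and sufficiently close to $1$ in $C^\infty$.
\end{cor}
\begin{proof}
The last two operators have the form \eqref{form} with $g=\varepsilon|dx|^2$ and $V=0$, and with $\varrho=\varepsilon\,dx$ and $\varrho=dx$ respectively.

In the proof of Theorem \ref{planethm} it is enough to have $O(\lambda^{-10})$ in place of $O(\lambda^{-\infty})$. The threshold for $\lambda$ therefore depends only on the geometry of the lattice, the constants in \eqref{dioph}, a lower bound for $a$, and finitely many derivatives of $a$ and $W$. By Theorem \ref{kam}, these are controlled uniformly in a neighbourhood of the constant coefficients. So the spectrum contains a fixed half-line $[E_*,\infty)$ throughout that neighbourhood.

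For constant coefficients, each $E>0$ is an interior point of some band. To see this, take $k$ on the ellipse $|k|^2_{g_0}=E$ and on none of its translates by $\Gamma^*\setminus\{0\}$. The eigenvalue $|k|_{g_0}^2$ is then simple and has nonzero gradient. The first band also contains an interval $[0,c]$ with $c>0$. Band edges depend continuously on the coefficients, and $0$ is always in the spectrum. By compactness, the spectrum contains $[0,E_*]$ for all sufficiently small perturbations.
\end{proof}

\begin{remark}
Theorem \ref{planethm} has no smallness assumption. For example, let $g=(\varepsilon_1(x_1)+\varepsilon_2(x_2))|dx|^2$ with smooth positive periodic $\varepsilon_i$. For small $c$, the graphs of
\[
\sqrt{\varepsilon_1+c}\,dx_1+\sqrt{\varepsilon_2-c}\,dx_2
\]
are regular Liouville tori. Their frequency ratio is strictly monotone in $c$, so almost all of them are KAM tori. The theorem thus contains the smooth case of the finiteness result of \cite{vorobets}, and allows any smooth periodic potential to be added.
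\end{remark}

\appendix
\section{}

We prove the two elementary lemmas used above. The first says that a moving quantity spends little time near a given value.

\begin{lem}\label{linger}
Let $w$ be a real Lipschitz function on a compact interval, and let $a,v>0$. Suppose that $w'\geq v$ almost everywhere on $\{|w|<a\}$, or that $w'\leq-v$ almost everywhere on this set. Then the set has measure at most $2a/v$.
\end{lem}
\begin{proof}
The function $\max(-a,\min(a,w))$ is Lipschitz, takes values in $[-a,a]$, and has derivative $w'1_{\{|w|<a\}}$ almost everywhere. Integrate this derivative over the interval.
\end{proof}

The second is a standard weak form of the Remez inequality.

\begin{lem}\label{remez}
Let $U$ be a nonempty open subset of a torus $(\R/2\pi\Z)^n$. There is a constant $C$ such that
\[
\sup|T|\leq C^l\sup_U|T|
\]
for every $l\geq1$ and every trigonometric polynomial $T$ of degree at most $l$ in each variable.
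\end{lem}
\begin{proof}
We may assume that $U$ is a product of short arcs, and treat one variable at a time. The function $e^{il\theta}T(\theta)$ is a polynomial of degree at most $2l$ in $e^{i\theta}$. Interpolate it at $2l+1$ equally spaced points of the arc. The product of the distances from the $j$-th node to the others is at least
\[
(c/l)^{2l}j!\,(2l-j)!\geq C^{-l}.
\]
Each Lagrange basis polynomial is therefore at most $(4C)^l$ on the unit circle, and the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{hassell} A. Hassell, \emph{Ergodic billiards that are not quantum unique ergodic}, with an appendix by the author and L. Hillairet, Ann. of Math. (2) \textbf{171} (2010), 605--618.
\end{thebibliography}

\end{document}
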